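# The correlation gap of bipartite matching is the Karp–Sipser constant

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $x$ be a fractional matching in a weighted bipartite graph, and keep each edge $e$ independently with probability $x_e$. We prove that the expected maximum weight of a matching among the kept edges is at least $\gamma=0.54406\ldots$ times the weight of $x$. This meets the upper bound of Karp and Sipser and improves the previous lower bound of $0.509$. It determines the optimal balance of a contention resolution scheme for bipartite matchings, as conjectured by Nuti and Vondrák. We also find the optimal constant for every scaling $b\in(0,1]$ of the matching polytope. For the intersection of two arbitrary matroids, we improve the lower bound from $0.432$ to $1/2$.

## 1. Introduction

Let $\mathcal I$ be a downward-closed family on a finite set $E$, and let $P$ be the convex hull of its incidence vectors. For weights $w\ge0$, the *weighted rank function* is
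$$\nu(S)=\max\{w(I): I\subseteq S,\ I\in\mathcal I\}.$$
Let $R(x)$ contain each element $e$ independently with probability $x_e$. The *correlation gap* is the infimum of $\mathbb E\,\nu(R(x))/(w\cdot x)$ over $x\in P$ and $w\ge 0$.

Building on [1], Yan [19] showed that the correlation gap of the weighted rank function explains the performance of posted-price mechanisms. (He uses the reciprocal ratio.) He obtained the sharp constants for matroids and for $k$-unit auctions.

Chekuri, Vondrák and Zenklusen [6] showed that the same quantity governs contention resolution. A *$c$-balanced contention resolution scheme* for $x$ selects a feasible set $I\subseteq R(x)$ with $\Pr[e\in I]\ge c\,x_e$ for every $e$. The best $c$ attainable for all $x\in P$ equals the correlation gap.

### Previous results

For bipartite matchings, the following lower bounds were known.

| Bound | Source |
|---|---|
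| $(1-1/\mathrm e)^2\approx0.399$ | Chekuri, Vondrák and Zenklusen [6] |
| $0.448$ | Guruganesh and Lee [11] |
| $0.476$, optimal among monotone schemes | Bruggmann and Zenklusen [5] |
| $0.478$, by a random-order online scheme | MacRury, Ma and Grammel [15] |
| $0.509$ | Nuti and Vondrák [17] |

The work of Karp and Sipser [13] on sparse random graphs gives the upper bound $\gamma=2(1-\lambda)-\lambda^2$, where $\lambda=\mathrm e^{-\lambda}$. Nuti and Vondrák attained $\gamma$ on simple graphs in the limit $\|x\|_\infty\to0$, where $R(x)$ is locally a tree. They conjectured that $\gamma$ is the correlation gap of bipartite matching with no restriction on $x$ [17, §1.1].

For the intersection of two arbitrary matroids, the best previous bound we know of is $(1-\mathrm e^{-2})/2\approx0.432$. MacRury, Nuti and Vondrák [16] achieve it with a random-order online scheme.

### New results

For $b\in(0,1]$, let $\lambda=\lambda(b)$ be the root of $\lambda=\mathrm e^{-b\lambda}$, and put
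$$\gamma(b)=\frac{2-2\lambda-b\lambda^2}{b}.$$
Thus $\gamma(1)=0.54406\ldots$.

**Theorem 1.** Let $G=(V,E)$ be a bipartite graph, with parallel edges allowed. Let $b\in(0,1]$, and let $x\ge0$ satisfy $\sum_{e\ni v}x_e\le b$ at every vertex $v$. Then for all $w\ge0$,
$$\mathbb E\,\nu(R(x))\ \ge\ \gamma(b)\;w\cdot x .$$
For every $b$, the constant $\gamma(b)$ is best possible.

**Theorem 2.** Let $\mathcal I$ be the family of common independent sets of two matroids, and let $x\in bP$ with $b\in(0,1]$. Then for all $w\ge0$,
$$\mathbb E\,\nu(R(x))\ \ge\ \frac{w\cdot x}{1+b}.$$

**Corollary 3.** For $x\in bP$, bipartite matchings admit a $\gamma(b)$-balanced contention resolution scheme, and this is optimal. Intersections of two matroids admit a $1/(1+b)$-balanced scheme. Up to an additive $\varepsilon$, both guarantees can be achieved in time polynomial in the input size and $1/\varepsilon$.

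### Method

Part of our proof resembles Yan's analysis of $k$-unit auctions. There, prices that do not depend on the bidders' own randomness produce an independent demand set $S$. Slicing the weights into levels reduces the weighted rank to $\min(|S|,k)$, and the Poisson distribution gives the sharp constant.

We run such an auction at every vertex $v$, with prices equal to marginal values in the graph with $v$ deleted. The main new step is a deterministic inequality (Lemma 5) that bounds the optimal matching from below in terms of these local auctions, with $k=1$ and $k=2$. It holds in every bipartite graph, so no approximation by trees is needed. The dependence between neighbouring auctions is then controlled by the fact that vertices on the same side are substitutes.

Several ingredients come from elsewhere. Recursion (1) below is the cavity recursion for matchings; see [2]. Optimal dual solutions were used for this problem in [11], and Poisson multiplicities in [5]. Pairing level $s$ at one end of an edge $e$ with level $w_e-s$ at the other is the unfolding idea of [12]. Theorem 2 uses a weighted form of the violator-counting argument of [10].

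Throughout, $t^+=\max(t,0)$. We discard elements with $x_e=0$ and assume $W:=w\cdot x>0$.

## 2. An inequality for assignment prices

Let $G$ have sides $V_1,V_2$. Let $H$ be a finite multiset of edges of $G$, whose members we call *copies*. We write $H-c$ for the result of deleting one copy $c$, and $H-v$ for the result of deleting all copies at a vertex $v$.

The *marginal value* of $v$ is
$$g_v(H)=\nu(H)-\nu(H-v)\ge0 .$$
For every edge $e=uv$ of $G$, present in $H$ or not, the *bid* of $e$ at $v$ is
$$z_{e,v}(H)=w_e-g_u(H-v)\le w_e .$$
The bids at $v$ depend only on $H-v$.

Let $z_v^{(1)}\ge z_v^{(2)}$ be the two largest of the numbers $z_{c,v}(H)^+$ over the copies $c\in H$ at $v$, padded with zeros if necessary. A matching either misses $v$ or uses exactly one copy at $v$. Hence
$$g_v(H)=z_v^{(1)}. \tag{1}$$

The next lemma collects classical facts due to Shapley [18], Demange [7] and Leonard [14]. We include a proof.

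**Lemma 4.**

(a) If $u\neq v$ are on the same side, then $g_u(H)\le g_u(H-v)$. If they are on opposite sides, then $g_u(H)\ge g_u(H-v)$.

(b) Let $h_v$ be the maximum of $(w_c-g_u(H))^+$ over the copies $c=uv\in H$ at $v$, with $h_v=0$ if there are none. Then
$$2\nu(H)\ge\sum_{v\in V}\big(g_v(H)+h_v\big).$$

*Proof.* A *cover* of $H$ is a vector $y\in\mathbb R_{\ge0}^V$ with $y_u+y_v\ge w_c$ for every copy $c=uv$. By Egerváry's theorem, the least total weight of a cover is $\nu(H)$. We first show that
$$g_u(H)=\max\{y_u: y\text{ is an optimal cover of }H\}. \tag{2}$$

If $y$ is optimal, setting $y_u$ to zero gives a cover of $H-u$, so $y_u\le g_u(H)$. Conversely, attach to $u$ a pendant edge of weight $g_u(H)$. This does not change $\nu$. An optimal cover of the enlarged graph must therefore vanish at the new vertex, and so it has $y_u\ge g_u(H)$. This proves (2).

(a) Suppose $v\in V_2$; the other case is symmetric. Let $y$ and $y'$ be optimal covers of $H$ and $H-v$, respectively. Note that $y'_v=0$. Define two vectors:

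- $y^{\uparrow}$ equals $\max(y,y')$ on $V_1$, $\min(y,y')$ on $V_2\setminus\{v\}$, and $y_v$ at $v$.
- $y^{\downarrow}$ equals $\min(y,y')$ on $V_1$, $\max(y,y')$ on $V_2\setminus\{v\}$, and $0$ at $v$.

They cover $H$ and $H-v$, respectively, and their sum is $y+y'$. Hence both are optimal.

For $u\in V_1$, choose $y'$ with $y'_u=g_u(H-v)$. Then $g_u(H)\ge y^\uparrow_u\ge g_u(H-v)$. For $u\in V_2\setminus\{v\}$, choose $y$ with $y_u=g_u(H)$. Then $g_u(H-v)\ge y^\downarrow_u\ge g_u(H)$.

(b) By the same uncrossing argument, the optimal covers of $H$ are closed under taking the maximum on $V_1$ and the minimum on $V_2$. By (2), some optimal cover therefore has $y_u=g_u(H)$ for all $u\in V_1$ simultaneously. This cover must have $y_v\ge h_v$ on $V_2$. Hence
$$\nu(H)\ge\sum_{u\in V_1}g_u(H)+\sum_{v\in V_2}h_v .$$
Add the same inequality with the sides exchanged. ∎

**Lemma 5.** For every $H$,
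$$4\nu(H)\ \ge\ \sum_{v\in V}\Big[\,2\big(z_v^{(1)}+z_v^{(2)}\big)-\sum_{c\ni v}z_{c,v}(H)^+ +\sum_{c\ni v}\big(w_c-g_v(H-c)\big)^+\Big],$$
where the inner sums run over the copies in $H$ at $v$.

*Proof.* Fix $v$. For a copy $c=uv$, put
$$O_{c,v}=z_{c,v}(H)^+-\big(w_c-g_u(H-c)\big)^+ .$$
Since $(H-c)-v=H-v$, Lemma 4(a) gives $g_u(H-c)\ge g_u(H-v)$. Thus $O_{c,v}\ge0$. We claim that
$$\sum_{c\ni v}O_{c,v}\ \ge\ 2\big(z_v^{(2)}-h_v\big). \tag{3}$$

This is clear if $z_v^{(2)}=0$. Otherwise, let $c_1=u_1v$ and $c_2=u_2v$ be distinct copies with bids $z_v^{(1)}$ and $z_v^{(2)}$. Deleting a copy at $v$ does not change the other bids at $v$. So (1) gives, for $i=1,2$,
$$\nu(H)-\nu(H-c_i)=g_v(H)-g_v(H-c_i)=z_v^{(i)}-z_v^{(2)} .$$
Since $(H-c_i)-u_i=H-u_i$, the left side also equals $g_{u_i}(H)-g_{u_i}(H-c_i)$. Consequently
$$\big(w_{c_i}-g_{u_i}(H-c_i)\big)^+\le h_v+z_v^{(i)}-z_v^{(2)} .$$
This says that $O_{c_i,v}\ge z_v^{(2)}-h_v$ for $i=1,2$, which proves (3).

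Lemma 4(b), together with (1) and (3), now yields
$$4\nu(H)\ge\sum_v\Big[2z_v^{(1)}+2z_v^{(2)}-\sum_{c\ni v}O_{c,v}\Big].$$
Expand $O_{c,v}$, and count each term $(w_c-g_u(H-c))^+$ at the endpoint $u$ instead of at $v$. ∎

## 3. Proof of Theorem 1

Fix $b$, and write $\gamma=\gamma(b)$. Define
$$\varphi(m)=\mathbb E\min\big(\mathrm{Poisson}(m),2\big)=2-(2+m)\mathrm e^{-m}.$$
We need one analytic lemma, which is proved in Section 4.

**Lemma 6.** There are continuous nondecreasing functions $L_0,L_1:[0,b]\to\mathbb R$ with the following properties.

(a) Whenever $0\le m\le d\le b$ and $d>0$,
$$\frac{\varphi(m)-m/2}{d}+\frac{\mathrm e^{-m}}2\ \ge\ \Big(1-\frac md\Big)L_0(m)+\frac md\,L_1(m).$$

(b) Put $\Lambda(a,a')=(1-\mathrm e^{-a'})L_0(a)+\mathrm e^{-a'}L_1(a)$. Then for all $a,a'\in[0,b]$,
$$\Lambda(a,a')+\Lambda(a',a)\ge2\gamma .$$

### Step 1: Poisson multiplicities

Let $H$ contain $N_e$ copies of each edge $e$, where the $N_e\sim\mathrm{Poisson}(x_e)$ are independent. We have $\Pr[N_e\ge1]\le x_e$, and $\nu$ is monotone and depends only on which edges are present. Therefore $\mathbb E\,\nu(R(x))\ge\mathbb E\,\nu(H)$. We will show that $\mathbb E\,\nu(H)\ge\gamma W$.

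### Step 2: The auction at one vertex

For a vertex $v$ and a level $s>0$, define
$$d_v(s)=\sum_{e\ni v}x_e\,\mathbf 1[w_e>s],\qquad m_v(s)=\sum_{e\ni v}x_e\,\mathbf 1[z_{e,v}(H)>s].$$
These sums run over the edges of $G$. We have $0\le m_v(s)\le d_v(s)\le b$.

Condition on $H-v$. This fixes all bids at $v$ and reveals nothing about the multiplicities at $v$. So the number $K_v(s)$ of copies at $v$ that bid more than $s$ is conditionally Poisson with mean $m_v(s)$.

Slicing by levels gives
$$z_v^{(1)}+z_v^{(2)}=\int_0^\infty\min(K_v(s),2)\,ds,\qquad \sum_{c\ni v}z_{c,v}(H)^+=\int_0^\infty K_v(s)\,ds .$$
The expectations of these two quantities are $\int_0^\infty\mathbb E\,\varphi(m_v(s))\,ds$ and $\int_0^\infty\mathbb E\,m_v(s)\,ds$.

For the last term of Lemma 5, we use the identity $\mathbb E[N\psi(N-1)]=\mu\,\mathbb E\,\psi(N)$ for $N\sim\mathrm{Poisson}(\mu)$. It gives
$$\mathbb E\sum_{c\ni v}\big(w_c-g_v(H-c)\big)^+=\sum_{e\ni v}x_e\,\mathbb E\big(w_e-g_v(H)\big)^+=\int_0^\infty d_v(s)\Pr[g_v(H)\le s]\,ds .$$
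By (1), $\Pr[g_v(H)\le s]=\Pr[K_v(s)=0]=\mathbb E\,\mathrm e^{-m_v(s)}$. Taking expectations in Lemma 5, we obtain
$$4\,\mathbb E\,\nu(H)\ \ge\ \sum_v\int_0^\infty\mathbb E\Big[2\varphi(m_v(s))-m_v(s)+d_v(s)\,\mathrm e^{-m_v(s)}\Big]ds. \tag{4}$$
The integrand vanishes when $d_v(s)=0$.

### Step 3: A random edge, endpoint and level

Independently of $H$, draw a triple $(e,v,s)$ with density $x_e/(2W)$ on the set
$$\{(e,v,s): e\in E,\ v\text{ an endpoint of }e,\ 0<s<w_e\}.$$
Let $u$ be the other endpoint of $e$. Put
$$m=m_v(s),\qquad d=d_v(s),\qquad D=\mathbf 1[z_{e,v}(H)>s].$$

The pair $(v,s)$ has density $d_v(s)/(2W)$. So (4) says
$$\frac{\mathbb E\,\nu(H)}W\ \ge\ \mathbb E\Big[\frac{\varphi(m)-m/2}{d}+\frac{\mathrm e^{-m}}2\Big].$$

Given $(H,v,s)$, each edge $e$ at $v$ with $w_e>s$ is drawn with probability $x_e/d$. Hence $\Pr[D=1\mid H,v,s]=m/d$. Lemma 6(a) now gives
$$\frac{\mathbb E\,\nu(H)}W\ \ge\ \mathbb E\,L_D(m). \tag{5}$$

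### Step 4: Deleting both endpoints

Define
$$a=\sum_{f\ni v,\ f\not\ni u}x_f\,\mathbf 1[z_{f,v}(H-u)>s],\qquad a'=\sum_{f\ni u,\ f\not\ni v}x_f\,\mathbf 1[z_{f,u}(H-v)>w_e-s],$$
where $f$ ranges over the edges of $G$. Both numbers lie in $[0,b]$, and both are determined by $(e,v,s)$ and $H-u-v$. We need three facts about them.

**(i) We have $a\le m$.** Let $f=u'v$ with $u'\ne u$. The vertices $u'$ and $u$ are on the same side. Applying Lemma 4(a) to $H-v$ gives
$$z_{f,v}(H-u)=w_f-g_{u'}(H-v-u)\le w_f-g_{u'}(H-v)=z_{f,v}(H).$$

**(ii) We have $\Pr[D=1\mid e,v,s,H-u-v]=\mathrm e^{-a'}$ almost surely.** By definition, $D=1$ exactly when $g_u(H-v)<w_e-s$. Marginal values take only finitely many values, and $s$ has a density. So the tie $g_u(H-v)=w_e-s$ has probability zero.

Apply (1) at the vertex $u$ of $H-v$. Outside the tie, $D=1$ exactly when no copy $f$ at $u$ in $H-v$ has $z_{f,u}(H-v)>w_e-s$. Under the conditioning, the number of such copies is Poisson with mean $a'$.

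**(iii) The pairs $(a,a')$ and $(a',a)$ have the same distribution.** The map $(e,v,s)\mapsto(e,u,w_e-s)$ preserves the distribution of the triple and exchanges $a$ with $a'$.

Since $L_0$ and $L_1$ are nondecreasing, we may apply (i), (ii), (iii) and Lemma 6(b) in turn:
$$\mathbb E\,L_D(m)\ \ge\ \mathbb E\,L_D(a)=\mathbb E\,\Lambda(a,a')=\tfrac12\,\mathbb E\big[\Lambda(a,a')+\Lambda(a',a)\big]\ \ge\ \gamma .$$
Together with (5), this proves the inequality in Theorem 1.

### Sharpness

This direction is known. Karp and Sipser [13] proved that, for $b\le1$, the matching number of $G(n,b/n)$ divided by $n$ tends to $1-\lambda-b\lambda^2/2$. The matching number per vertex is determined by the local weak limit [4]. The random bipartite graph on $n+n$ vertices with edge probability $b/n$ has the same local limit as $G(n,b/n)$, namely the Poisson$(b)$ Galton–Watson tree.

So take $G=K_{n,n}$ with $x_e=b/n$ and $w_e=1$. Then $W=bn$, while $\mathbb E\,\nu(R(x))=(2-2\lambda-b\lambda^2+o(1))\,n$. ∎

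## 4. Proof of Lemma 6

The root $\lambda(b)$ decreases with $b$, and $\lambda(1)=0.56714\ldots$. Since $b\lambda=-\ln\lambda$, we have
$$\lambda>0.567,\qquad 1-\lambda<0.433,\qquad b\lambda<0.568 .$$

Put $\theta=\lambda-\frac12>0.067$. Define the continuously differentiable functions
$$\xi(A)=\begin{cases}\frac19A^3,&A\ge0,\\[2pt] \frac76|A|^3,&A<0,\end{cases}\qquad\qquad \eta(A)=\begin{cases}0,&A\ge0,\\[2pt] -A^2,&A<0.\end{cases}$$
For $j\in\{0,1\}$, set
$$L_j(m)=\gamma-\theta A+\xi(A)+(j-\lambda)\big(\theta+\eta(A)\big),\qquad\text{where }A=\mathrm e^{-m}-\lambda .$$

**Monotonicity.** Since $A$ decreases with $m$, it suffices to show that $\xi'(A)+(j-\lambda)\eta'(A)\le\theta$.

For $0\le A\le1-\lambda$, the left side is $A^2/3<0.063$. For $A<0$, it is at most
$$-\tfrac72A^2+2(1-\lambda)|A|\le\tfrac27(1-\lambda)^2<0.054 .$$

**Property (b).** Put $A=\mathrm e^{-a}-\lambda$ and $B=\mathrm e^{-a'}-\lambda$. Then $\Lambda(a,a')=\gamma-\theta A+\xi(A)+B(\theta+\eta(A))$, so
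$$\Lambda(a,a')+\Lambda(a',a)-2\gamma=\xi(A)+\xi(B)+B\,\eta(A)+A\,\eta(B).$$

If $A$ and $B$ are both nonnegative or both negative, every term on the right is nonnegative. Otherwise we may assume $A<0\le B$. The AM–GM inequality then gives
$$\xi(A)+\xi(B)=\tfrac7{12}|A|^3+\tfrac7{12}|A|^3+\tfrac19B^3\ \ge\ \big(\tfrac{49}{48}\big)^{1/3}A^2B\ \ge\ -B\,\eta(A),$$
and $\eta(B)=0$. This proves (b).

**Property (a).** The left side minus the right side equals
$$\frac{\varphi(m)-(\lambda+\eta(A))\,m}{d}+\frac{\mathrm e^{-m}}2-L_0(m). \tag{6}$$

We first reduce to the case $d=b$. We have $\varphi(0)=0$, $\varphi'(0)=1$ and $\varphi''(m)=-m\,\mathrm e^{-m}\ge-m$. Hence $\varphi(m)\ge m-m^3/6\ge(1-b^2/6)\,m$. Also
$$1-\lambda=1-\mathrm e^{-b\lambda}\ge b\lambda\,\mathrm e^{-b\lambda}=b\lambda^2\ge b^2/6 .$$
Thus $\varphi(m)\ge\lambda m$. Since $\eta\le0$, the first numerator in (6) is nonnegative, and (6) is smallest at $d=b$.

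Now let $d=b$, $t=m/b\in[0,1]$ and $\delta=t-\lambda$. Then (6) equals $F(t)-\xi(A)-\delta\,\eta(A)$, where
$$F(t)=\frac{\varphi(bt)}b+\lambda\big(\mathrm e^{-bt}-t\big)-\gamma .$$
Direct calculation gives $F(\lambda)=F'(\lambda)=0$ and $F''(t)=-b^2\mathrm e^{-bt}\delta$. The numbers $A=\mathrm e^{-bt}-\lambda$ and $\delta$ have opposite signs, so $F''(t)\ge-b^2\lambda\delta$. Integrating twice from $\lambda$ gives $F(t)\ge-b^2\lambda\delta^3/6$. It remains to prove that
$$\xi(A)+\delta\,\eta(A)\ \le\ -\frac{b^2\lambda}{6}\,\delta^3. \tag{7}$$

Both sides vanish when $\delta=0$. Otherwise, put $r=|A|/|\delta|$.

*Case $\delta<0$.* Here $A>0$. Convexity of $\mathrm e^{-bt}$ on $[0,\lambda]$ gives $r\le(1-\lambda)/\lambda$. This ratio is less than $0.77$. It is also at most $b$, because $1-\mathrm e^{-b\lambda}\le b\lambda$. So the left side of (7) is
$$\frac{r^3}9|\delta|^3\le\frac{0.77}{9}\,b^2|\delta|^3\le\frac{\lambda}{6}\,b^2|\delta|^3 .$$

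*Case $\delta>0$.* Here $A<0$, and the left side of (7) is $-r^2(1-\frac76r)\,\delta^3$. We have
$$r=b\lambda\,\frac{1-\mathrm e^{-y}}{y},\qquad\text{where } y=b\delta<0.433 .$$
The fraction decreases with $y$ and exceeds $0.81$ at $y=0.433$. So $0.81\,b\lambda\le r\le b\lambda<\frac47$. The function $r^2(1-\frac76r)$ increases on $[0,\frac47]$. Therefore
$$r^2\big(1-\tfrac76r\big)\ \ge\ 0.81^2\,b^2\lambda^2\,(1-0.945\cdot0.568)\ >\ 0.3\,b^2\lambda^2\ >\ \frac{b^2\lambda}6 .$$

This proves (7) in both cases. ∎

## 5. Proof of Theorem 2

Let the matroids be $\mathcal M_1$ and $\mathcal M_2$. Neither has a loop, since every $x_e$ is positive. For $p\in\mathbb R^E_{\ge0}$, let $c_i(p)$ be the maximum $p$-weight of an independent set of $\mathcal M_i$. Since $x\in bP$,
$$x\cdot p\le b\,c_i(p). \tag{8}$$

In this section, a *cover* of $S\subseteq E$ is a pair $p,q\in\mathbb R^E_{\ge0}$ with $p_e+q_e\ge w_e$ for all $e\in S$. Its *cost* is $c_1(p)+c_2(q)$. The weighted matroid intersection theorem [8, 9] states that the minimum cost of a cover of $S$ is $\nu(S)$.

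### Two canonical optimal covers

Fix a maximum-weight common independent set $I\subseteq S$. Introduce a symbol $0$, with $w_0=p_0=q_0=0$. For $e\in E\setminus I$, let $C_i(e)$ be the circuit of $I+e$ in $\mathcal M_i$ with $e$ removed. If $I+e$ is independent in $\mathcal M_i$, let $C_i(e)=\{0\}$.

A cover of $S$ is optimal exactly when $p+q=w$ on $I$, $p(I)=c_1(p)$ and $q(I)=c_2(q)$. By the optimality criterion for a single matroid, the last two conditions are equivalent to
$$p_e\le\min_{f\in C_1(e)}p_f,\qquad q_e\le\min_{f\in C_2(e)}q_f\qquad\text{for all }e\in E\setminus I. \tag{9}$$

Consider the following system in variables $(\pi_f)_{f\in I}$, with $\pi_0=0$:
$$\begin{aligned}&0\le\pi_f\le w_f&&\text{for }f\in I,\\ &\pi_{f'}\le\pi_f+w_{f'}-w_e&&\text{for }e\in S\setminus I,\ f\in C_1(e),\ f'\in C_2(e).\end{aligned} \tag{10}$$
For every optimal cover $(p,q)$, the restriction of $p$ to $I$ solves (10). Conversely, every solution extends to an optimal cover: put $p=\pi$ and $q=w-\pi$ on $I$, and take equality in (9).

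The solution set of (10) is nonempty, compact and closed under coordinatewise maximum. So it has a largest element $\pi^*$. Let $(p^S,q^S)$ be the extension of $\pi^*$.

By (9), $p^S$ is the coordinatewise largest first component of an optimal cover. Likewise, $q^S$ is the largest second component among the optimal covers with first component $p^S$. This description shows that the pair does not depend on the choice of $I$.

Exchanging the roles of the two matroids gives another optimal cover $(\hat p^S,\hat q^S)$. In it, $\hat q^S$ is the largest second component of any optimal cover. Define the *violations*
$$U_e(S)=(w_e-p^S_e-q^S_e)^+,\qquad \hat U_e(S)=(w_e-\hat p^S_e-\hat q^S_e)^+ .$$
Both vanish when $e\in S$.

**Lemma 7.** For every $S\subseteq E$,
$$\sum_{e\in S}\big(U_e(S-e)+\hat U_e(S-e)\big)\le2\nu(S).$$

*Proof.* We show that
$$\sum_{e\in S}U_e(S-e)\le\hat q^S(I)+q^S(I). \tag{11}$$
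By symmetry, the corresponding sum for $\hat U$ is at most $p^S(I)+\hat p^S(I)$. The two bounds add up to $2w(I)=2\nu(S)$.

*Elements of $I$.* Let $e\in I$, and put $\Delta=\nu(S)-\nu(S-e)\in[0,w_e]$. Lower the weight of $e$ by $\Delta$. The optimum over $S$ then becomes $\nu(S-e)$. Let $(p,q)$ be an optimal cover of $S$ for the lowered weights.

This pair is also an optimal cover of $S-e$, so $p_e\le p_e^{S-e}$. The pair $(p,q+\Delta\mathbf 1_e)$ covers $S$ for the original weights and costs at most $\nu(S)$. It is therefore optimal, and $q_e+\Delta\le\hat q_e^S$. Hence
$$U_e(S-e)\le(w_e-p_e)^+\le q_e+\Delta\le\hat q_e^S .$$
So the elements of $I$ contribute at most $\hat q^S(I)$ to the sum in (11).

*Elements of $S\setminus I$.* Form a digraph on $I\cup\{0\}$ as follows. For each constraint in the second line of (10) that is tight at $\pi^*$, add an arc $f\to f'$ labelled $e$. Whenever $\pi^*_{f'}=w_{f'}$, add an unlabelled arc $0\to f'$.

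Every element of $I$ is reachable from $0$. Otherwise we could raise $\pi^*$ by a small common amount on the unreachable set and still satisfy (10). Fix a spanning arborescence $T$ rooted at $0$.

Let $e\in S\setminus I$. The set $I$ is also optimal for $S-e$, and the system for $S-e$ is (10) without the constraints indexed by $e$. In particular, $p^{S-e}\ge p^S$. There are two cases.

- Suppose $e$ labels no arc of $T$. Then all the constraints in $T$ survive. By induction along $T$, every solution of the smaller system is at most $\pi^*$. So the canonical cover is unchanged, and $U_e(S-e)=0$.
- Suppose $e$ labels the arc of $T$ that enters $f'\in I$. Then $f'\in C_2(e)$, and
$$U_e(S-e)\le(w_e-p_e^S)^+\le q_e^S\le q^S_{f'}.$$

Exactly one arc of $T$ enters each $f'\in I$. So the elements of $S\setminus I$ contribute at most $q^S(I)$. This proves (11). ∎

### Completing the proof

Let $R=R(x)$. For every element $e$,
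$$w_e\le p_e^R+q_e^R+U_e(R-e).$$
Indeed, if $e\in R$, the first two terms suffice. If $e\notin R$, then $R-e=R$.

Multiply by $x_e$, sum over $e$, and take expectations. Using (8) and the independence of $R-e$ from the event $e\in R$, we get
$$W\le b\,\mathbb E\,\nu(R)+\mathbb E\sum_{e\in R}U_e(R-e).$$
The same inequality holds with $\hat U$ in place of $U$. Adding the two and applying Lemma 7 gives $2W\le(2b+2)\,\mathbb E\,\nu(R)$. ∎

## 6. Consequences

**Proof of Corollary 3.** The reduction is that of [6]; we include it for completeness. Fix $x$, and let $c$ be the constant from Theorem 1 or Theorem 2.

The vectors $(\Pr[e\in I])_{e\in E}$ achievable by contention resolution schemes form a compact, convex, downward-closed subset of $\mathbb R_{\ge0}^E$. For $w\ge0$, the maximum of the linear function $w$ on this set is $\mathbb E\,\nu(R(x))\ge c\,w\cdot x$. By the separation theorem, the set contains $cx$. Conversely, a $c'$-balanced scheme gives $\mathbb E\,\nu(R(x))\ge c'\,w\cdot x$. So optimality for matchings follows from the sharpness of Theorem 1.

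For the algorithm, let $\varepsilon\in(0,1)$ and $|E|\ge2$. Let $\mathrm{OPT}_w(S)$ be a maximum-weight feasible subset of $S$, with fixed tie-breaking. It is computable in polynomial time, given independence oracles in the matroid case. Start with the uniform distribution $\mu_1$ on $E$. For $t=1,\dots,T$, where $T=\lceil4\varepsilon^{-2}\ln|E|\rceil$, do the following.

1. Put $w^t_e=\mu_t(e)/x_e$, and draw a fresh sample $R_t$ of $R(x)$.
2. For each $e$, put $\ell_t(e)=\mathbf 1[e\in\mathrm{OPT}_{w^t}(R_t\cup\{e\})]$.
3. Let $\mu_{t+1}(e)$ be proportional to $\mu_t(e)\,(1-\varepsilon\ell_t(e)/2)$.

On the actual input $R$, choose $t$ uniformly at random and output $\mathrm{OPT}_{w^t}(R)$. Given $e\in R$, this selects $e$ with probability $\frac1T\sum_t\mathbb E\,\ell_t(e)$.

Given the earlier rounds, the expectation of $\mu_t\cdot\ell_t$ equals the expected $w^t$-weight of $\mathrm{OPT}_{w^t}(R(x))$. This is at least $c\,w^t\cdot x=c$. The standard regret bound for multiplicative weights [3] gives $\sum_t\ell_t(e)\ge\sum_t\mu_t\cdot\ell_t-\varepsilon T$ for every $e$. So the scheme is $(c-\varepsilon)$-balanced. ∎

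**The ex ante relaxation.** Suppose the elements are agents with independent nonnegative values of finite mean. Let $w_e(x_e)$ be the mean value of agent $e$, conditioned on its top $x_e$ quantile. The ex ante relaxation of welfare is $\max_{x\in P}\sum_ex_ew_e(x_e)$.

Take an optimal $x$, let $R$ be the set of agents in their top quantiles, and serve $\mathrm{OPT}_w(R)$. By independence, the expected welfare is $\mathbb E\,\nu(R(x))$. So the optimal expected welfare is at least $\gamma(1)$ times the relaxation in bipartite matching environments, and Bernoulli values on $K_{n,n}$ show that this is tight. For intersections of two matroids, it is at least half of the relaxation.

## 7. What remains open

Theorem 1 is false without bipartiteness. Replace each edge of $K_4$ by $k$ parallel edges, each with $x_e=1/(3k)$ and $w_e=1$. This point lies in the matching polytope and has weight $2$. As $k\to\infty$, each pair of vertices is joined with probability tending to $p=1-\mathrm e^{-1/3}$. Adding the probabilities of a nonempty matching and of a perfect matching gives
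$$\frac{\mathbb E\,\nu(R(x))}{w\cdot x}\ \longrightarrow\ \frac{2-\mathrm e^{-2}-(1-p^2)^3}{2}=0.5434\ldots<\gamma(1).$$

Three related questions are not settled here.

- Whether $\gamma(1)$ is the correlation gap for *simple* non-bipartite graphs.
- The exact constant for two matroids, which now lies between $1/2$ and $\gamma(1)$.
- The finer conjectures in [17, §1.3], which say that the uniform matrix is the exact minimizer on $K_{n,n}$ for each fixed $n$. Theorem 1 shows that it is a minimizer up to a factor $1+o(1)$.
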